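\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\begin{document}

\title{On the volume deficit and the total scalar curvature of balls in manifolds with sectional curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

By Bishop's inequality, a lower curvature bound limits the volume of a ball. One would like to know how much curvature a ball can contain if it has lost only a little volume. On a surface the Gauss-Bonnet formula gives the answer. In higher dimensions the question is a quantitative form of Yau's problem on integrals of scalar curvature.

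Let $(\mathcal{M}^{n},g)$, $n\geq2$, be a complete connected Riemannian manifold with sectional curvature $K\geq\kappa$. Let $V_{\kappa}(r)$ be the volume of an $r$-ball in the simply connected space form of curvature $\kappa$, so that $V_0(r)=\omega_nr^n$. The \textit{volume deficit} and the \textit{relative volume deficit} of $B(p,r)$ are
\[
D(p,r)=V_{\kappa}(r)-\Vol B(p,r),\qquad\delta(p,r)=\frac{D(p,r)}{V_{\kappa}(r)}.
\]
With $R$ denoting the scalar curvature, put
\[
R_{\kappa}=R-n(n-1)\kappa,\qquad\Ric_{\kappa}=\Ric-(n-1)\kappa g.
\]
Then $0\leq\Ric_{\kappa}\leq R_{\kappa}g$, and $R_{\kappa}$ controls the difference between the curvature tensor and that of the space form.

The following is known about the relation between these quantities.

\begin{enumerate}
\item Petrunin \cite{P-09} proved that
\begin{equation}
K\geq-1\quad\Longrightarrow\quad\int_{B(p,1)}R\leq C(n).\label{petrunin}
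\end{equation}
The weak continuity theorem of Lebedeva and Petrunin \cite{LP-24} implies that $\int_{B(p,1/2)}R_\kappa$ tends to zero with $\delta(p,1)$, but gives no rate. Hao and Zhu \cite{HZ-26} showed that (\ref{petrunin}) fails under a lower Ricci bound.

\item For noncompact $\mathcal{M}$ with $K\geq0$ and asymptotic volume ratio $v$, Jiang and Li \cite[Theorem 1.2]{JL-26} proved that $\int_{B(p,r)}R\leq C(n)(1-v)r^{n-2}$. In dimensions two and three they also obtained the local estimate
\begin{equation}
\int_{B(p,r/2)}R\leq C\,r^{n-2}\,\delta(p,r)\label{JL}
\end{equation}
\cite[Theorem 1.5]{JL-26}.

\item When $v$ is close to $1$, Hu \cite{Hu-26} found the optimal first order coefficient:
\[
2n\omega_n\delta(p,r)-C(1-v)^2\leq r^{2-n}\int_{B(p,r)}R\leq2n\omega_n(1-v)+C(1-v)^2.
\]
Xu \cite{X-26} proved that the middle term has a limit as $r\to\infty$, for any $v$, and bounded the limit sharply when $3\leq n\leq6$.
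\end{enumerate}

These works leave (\ref{JL}) open for $n\geq4$. A bound in terms of $v$ is no substitute, since it improves on (\ref{petrunin}) only when the entire manifold is nearly Euclidean. We prove (\ref{JL}) in every dimension and for every lower curvature bound, with the optimal weight at the boundary of the ball. We also prove a converse and a local formula with the sharp coefficient.

The method resembles that of Chow and Lu \cite{CL-04}, who build on Eschenburg, Schroeder and Strake \cite{ESS-89}. They replace the distance function by a convex Busemann function, so as to control certain parallel hypersurfaces from both sides. They then play the Gauss-Bonnet formula on these hypersurfaces against a relative volume estimate. We work inside a single ball. The Busemann function corresponds to an average of the squared distance. The Gauss-Bonnet formula corresponds to the divergence identity behind the first variation of total mean curvature, which holds in both odd and even dimensions. The guiding observation is this. \emph{The squared distance function, which is semiconcave, differs from a semiconvex function by an error whose gradient is linear in the volume deficit.}

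Two related ideas should be credited. Bochner formulas for semiconcave functions are a basic tool in \cite{P-09} and \cite{LP-24}. Averages of distance functions go back to Perelman \cite{Pe-94}, and Hu \cite{Hu-26} uses averages of Busemann functions with errors linear in $1-v$. Proposition \ref{convex} below is a local counterpart of his construction.

\section{Main results}

Throughout, $(\mathcal{M}^{n},g)$ is as above, and $c$ and $C$ are positive constants which depend only on $n$ unless we say otherwise. Our main theorem is proved in \S\ref{proof main}.

\begin{theorem}
\label{main}If $K\geq\kappa$ and $|\kappa|r^{2}\leq1$, then for every $p\in\mathcal{M}$
\[
\int_{B(p,r)}\left(r-d(p,x)\right)^{2}R_{\kappa}(x)\,dx\leq C\left(V_{\kappa}(r)-\Vol B(p,r)\right).
\]
In particular, (\ref{JL}) holds in every dimension when $K\geq0$.
\end{theorem}

No volume assumption is made, and $\mathcal{M}$ may be compact. The exponent $2$ cannot be lowered, and the linear dependence on the deficit cannot be improved; see Appendix B.

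Flat tori have volume deficit but no curvature, so a converse needs a further hypothesis.

\begin{theorem}
\label{converse}There is $\varepsilon=\varepsilon(n)>0$ such that if $K\geq\kappa$, $|\kappa|r^{2}\leq1$ and $\delta(p,r)\leq\varepsilon$, then
\[
\delta(p,r/40)\leq C\,r^{2-n}\int_{B(p,r)}R_{\kappa}.
\]
\end{theorem}

When $K\geq0$ we can identify the two quantities to first order. Define a distribution on $(0,\infty)$ by
\begin{equation}
E_{p}(t)=t^{2-n}\int_{B(p,t)}R\;-\;2\frac{d}{dt}\left(t^{2-n}\,\frac{\partial D(p,t)}{\partial t}\right).\label{def E}
\end{equation}
For $n=2$ the Gauss-Bonnet formula says that $E_{p}=0$ below the injectivity radius. The next theorem says that this remains true in all dimensions, up to an almost quadratic error.

\begin{theorem}
\label{sharp}Let $K\geq0$, $\eta\in C_{c}^{\infty}((0,1))$ and $\delta=\delta(p,10r)$. Then
\[
\left\vert \frac{1}{r}\int\eta(t/r)E_{p}(t)\,dt\right\vert \leq C(n,\eta)\,\delta^{2}\log(2/\delta),
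\]
where the right side is read as $0$ if $\delta=0$.
\end{theorem}

On a cone with volume ratio $v$, the term subtracted in (\ref{def E}) equals $2n\omega_n(1-v)$, which is Hu's coefficient. We do not know whether the logarithm is needed.

We give two consequences. The first is a linear curvature estimate in the setting of the volume sphere theorem.

\begin{corollary}
\label{sphere}If $K\geq1$, then $\int_{\mathcal{M}}\left(R-n(n-1)\right)\leq C\left(\Vol S^{n}-\Vol\mathcal{M}\right)$.
\end{corollary}

The second concerns the \textit{mm-curvature} of Kapovitch, Lytchak and Petrunin \cite{KLP-21}. It is said to be locally finite if the local integrals of $|1-\Vol B(x,t)/\omega_nt^n|$ are $O(t^2)$. For noncollapsed Ricci limit spaces, Bru\`e, Mondino and Semola \cite{BMS-23} obtained the order $o(t)$.

\begin{corollary}
\label{mm}If $K\geq-1$ and $\Vol B(p,1)\geq v_0>0$, then for $0<t\leq1$
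\[
\int_{B(p,1)}\left\vert 1-\frac{\Vol B(x,t)}{\omega_{n}t^{n}}\right\vert dx\leq C(n,v_0)\,t^{2}.
\]
Hence every noncollapsed limit of complete $n$-manifolds with $K\geq-1$ has locally finite mm-curvature.
\end{corollary}

Our argument does not cover Alexandrov spaces which are not such limits. Theorems \ref{converse} and \ref{sharp} and the corollaries are proved in \S\ref{further}.

\section{Relative volumes and convex functions}

The aim of this section is Proposition \ref{convex}, which supplies the replacement for the Busemann function. It uses only the comparison theorems of Bishop-Gromov and Toponogov.

\subsection{Relative volumes}

Let $\sn$ solve $\sn''+\kappa\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$. Put $\cs=\sn'$ and $m(t)=\int_{0}^{t}\sn$. Then
\[
\cs=1-\kappa m,\qquad\sn^{2}=2m-\kappa m^{2}.
\]
All radii below satisfy $|\kappa|t^{2}\leq1$, so $\cs(t)$ and $\sn(t)/t$ lie in $[1/2,2]$.

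Using polar coordinates, we regard a ball about the origin of $T_{x}\mathcal{M}$ as a ball in the space form. We write $\bar{d}$, $\mu$ and $B^{\kappa}(v,s)$ for the resulting distance, measure and balls. Call $v\in T_x\mathcal{M}$ \textit{minimal} if $|v|=d(x,\exp_{x}v)$. Toponogov's hinge comparison states that
\begin{equation}
d(\exp_{x}v,\exp_{x}v')\leq\bar{d}(v,v')\quad\text{for minimal }v,v'.\label{hinge}
\end{equation}

Let $j_{x}(v)$ be the Jacobian of $\exp_{x}$ with respect to $\mu$ if $v$ is minimal, and let $j_x(v)=0$ otherwise. Then $\exp_{x}$ pushes $j_{x}\mu$ forward to the Riemannian volume. By the Bishop-Gromov theorem, $j_{x}$ is nonincreasing along rays, with $j_x(0)=1$. So $\delta(x,r)$ is nondecreasing in $r$. The function
\[
\alpha_{x}(t)=\int_{S^{n-1}}\left(1-j_{x}(t\theta)\right)d\theta
\]
is also nondecreasing, it tends to $0$ with $t$, and
\begin{equation}
D(x,r)=\int_{|v|<r}(1-j_{x})\,d\mu=\int_{0}^{r}\alpha_{x}\sn^{n-1}dt.\label{D alpha}
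\end{equation}

The deficit can be moved from one center to another with no additive error.

\begin{lemma}
\label{move}Let $z=\exp_{x}v$ with $v$ minimal, and let $|v|+s\leq r$. Then
\[
D(z,s)\leq\int_{B^{\kappa}(v,s)}(1-j_{x})\,d\mu\leq D(x,r).
\]
\end{lemma}

\begin{proof}
By (\ref{hinge}), $\exp_{x}$ maps the minimal vectors in $B^{\kappa}(v,s)$ into $B(z,s)$. Hence $\Vol B(z,s)\geq\int_{B^{\kappa}(v,s)}j_{x}\,d\mu$, which is the first inequality. The second follows from (\ref{D alpha}).
\end{proof}

\subsection{A substitute for the Busemann function}

Until the end of \S\ref{radial} we assume $|\kappa|\leq10^{-2}$, fix $z\in\mathcal{M}$, and write
\[
t=d(z,\cdot),\qquad\nu=\nabla t,\qquad u=m(t),\qquad\delta=\delta(z,4).
\]
By (\ref{hinge}), $\Hess u\leq\cs(t)g$ in the support sense. The superdifferential $\partial u(x)$ is the convex hull of the vectors $-\sn(t)\tilde{z}/t$, where $\tilde{z}$ runs over the minimal vectors in $T_x\mathcal{M}$ with $\exp_{x}\tilde{z}=z$. At $z$ itself it is $\{0\}$.

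\begin{proposition}
\label{convex}There is a $C^{1}$ function $w$ with the following properties at every point $x$ with $t(x)\leq1$.

(i) $\Hess w\geq(\cs(t)-C\delta)g$ in the support sense.

(ii) $|\nabla w(x)-\xi|\leq C\delta$ for all $\xi\in\partial u(x)$.

\noindent Moreover, at these points,

(iii) $\partial u(x)$ has diameter at most $C\delta\,t(x)$.
\end{proposition}

\begin{proof}
Fix a smooth nonincreasing function $\varphi\geq0$ on $[0,\infty)$, supported in $[0,1/4]$, and multiply it by a constant so that $\int\varphi(m(|v|))\cs(|v|)\,d\mu=1$. Note that $\varphi(m(s))=0$ for $s\geq3/4$. Define
\[
w(x)=\int_{\mathcal{M}}\varphi\left(m(d(x,y))\right)u(y)\,dy.
\]
The cut locus of each point has measure zero, so $w$ is $C^{1}$ by dominated convergence.

Fix $x$ with $t(x)\leq1$ and any minimal $\tilde{z}\in T_{x}\mathcal{M}$ with $\exp_{x}\tilde{z}=z$. On $T_{x}\mathcal{M}$ put $\bar{u}=m(\bar{d}(\tilde{z},\cdot))$ and $U=u\circ\exp_{x}$. We claim that
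\begin{equation}
\int_{|v|<1}|Uj_{x}-\bar{u}|\,d\mu\leq C\delta.\label{L1}
\end{equation}
By (\ref{hinge}), $U\leq\bar{u}$ wherever $j_{x}>0$. Hence the integrand equals $\bar{u}(1-j_{x})+(\bar{u}-U)j_{x}$. The first term contributes at most $CD(x,1)$.

For the second term let $\chi(s)=\max\{m(2)-s,0\}$. Wherever $j_x>0$ we have $\chi(U)\geq\chi(\bar{u})$, and if also $|v|<1$ then $\chi(U)-\chi(\bar{u})=\bar{u}-U$. Since $j_{z}\leq1$ and the space form is homogeneous,
\[
\int_{|v|<3}\chi(U)j_{x}\,d\mu\leq\int_{\mathcal{M}}\chi(u)\leq\int_{|v|<3}\chi(\bar{u})\,d\mu.
\]
Here we used that $\chi(\bar u)$ vanishes outside $B^\kappa(\tilde z,2)\subset\{|v|<3\}$. Therefore
\[
\int_{|v|<1}(\bar{u}-U)j_{x}\,d\mu\leq\int_{|v|<3}\chi(\bar{u})(1-j_{x})\,d\mu\leq CD(x,3).
\]
Lemma \ref{move} gives $D(x,3)\leq D(z,4)\leq C\delta$, and (\ref{L1}) follows.

For small $a\in T_{x}\mathcal{M}$ set
\begin{align*}
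W(a)&=\int_{|v|<1}\varphi\left(m(\bar{d}(a,v))\right)U(v)j_{x}(v)\,d\mu(v),\\
\overline{W}(a)&=\int_{|v|<1}\varphi\left(m(\bar{d}(a,v))\right)\bar{u}(v)\,d\mu(v).
\end{align*}
Both functions are smooth. Since $\varphi$ is nonincreasing and $U\geq0$, (\ref{hinge}) gives $w(\exp_{x}a)\geq W(a)$, with equality at $a=0$.

By the law of cosines, the mean of $\bar{u}$ over the model sphere of radius $s$ about $a$ is $\cs(s)\bar{u}(a)+m(s)$. So $\overline{W}-\bar{u}$ is constant, and
\[
\nabla\overline{W}(0)=-\sn(t)\tilde{z}/t,\qquad\Hess\overline{W}(0)=\cs(t)g.
\]
By (\ref{L1}), the first and second derivatives of $W-\overline{W}$ at $0$ are at most $C\delta$. Thus $W\circ\exp_x^{-1}$ is a lower support function as required in (i). Also $\nabla w(x)=\nabla W(0)$, and since $\tilde{z}$ was arbitrary we obtain (ii).

For (iii), rescale so that $t(x)$ becomes $1$ and apply (ii). In the original metric this bounds the diameter of $\partial u(x)$ by $C\delta(z,4t)\,t\leq C\delta\,t$.
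\end{proof}

The smoothing theorem of Greene and Wu \cite{GW-79} preserves one-sided Hessian bounds up to arbitrarily small errors. So near any compact subset of $B(z,1)$ there are smooth functions $u_{i}\rightarrow u$ and $w_{i}\rightarrow w$, converging uniformly, with
\begin{equation}
\Hess u_{i}\leq\left(\cs(t)+\tfrac{1}{i}\right)g,\qquad\Hess w_{i}\geq\left(\cs(t)-C\delta-\tfrac{1}{i}\right)g.\label{smooth}
\end{equation}
These bounds and the uniform convergence imply that the gradients are uniformly bounded. They also imply that, for every $x$, the sequence $\nabla u_{i}(x)$ accumulates only in $\partial u(x)$ and $\nabla w_{i}(x)\rightarrow\nabla w(x)$.

\section{Proof of the main result\label{proof main}}

We first express the radial Ricci curvature of one center in terms of relative volumes (Proposition \ref{ricci}). Theorem \ref{main} then follows by averaging over centers and a covering argument.

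\subsection{The defect in the Hessian comparison}

On $B(z,2)$ define
\[
A=\cs(t)g-\Hess u,\qquad b=\tr A,\qquad T=b\,g-A.
\]
Here $A$ is a nonnegative tensor-valued Radon measure. Its regular part measures the failure of the distance spheres to have the second fundamental form of the model, and its singular part lies on the cut locus. Write $A=\beta\,b$, where $\beta\geq0$ and $\tr\beta=1$. Then $T=(g-\beta)b\geq0$ and $\tr T=(n-1)b$.

\begin{lemma}
\label{defect}(i) For every smooth vector field $X$ with compact support,
\[
\int\langle T,\nabla X\rangle=-\int\Ric_{\kappa}(\nabla u,X).
\]

(ii) The push-forward of $b$ under $t$ is $\sn^{n}d\alpha_{z}$. In particular $b(B(z,1))\leq C\delta$.

(iii) For $b$-almost every $x$ there is $\xi^{\ast}\in\partial u(x)$ with $\beta(\xi^{\ast},\cdot)=0$.
\end{lemma}

\begin{proof}
(i) The Ricci identity $\operatorname{div}\Hess u=d\Delta u+\Ric(\nabla u,\cdot)$ is linear in $u$, so it holds for distributions. Since $\cs(t)=1-\kappa u$, we get
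\[
\operatorname{div}T=(-n\kappa\,du-d\Delta u)-(-\kappa\,du-\operatorname{div}\Hess u)=\Ric_{\kappa}(\nabla u,\cdot).
\]

(ii) For $f\in C_c^\infty((0,2))$, integration by parts gives
\[
\int f(t)\,db=\int_{\mathcal{M}}(n\cs f+\sn f')=\int(\sn^{n}f)'\,(n\omega_n-\alpha_{z})\,dt=\int f\sn^{n}d\alpha_{z}.
\]
There is no mass at $z$, where $u$ is smooth. Finally $\alpha_{z}(1)\leq CD(z,2)$ by (\ref{D alpha}).

Part (iii) is a weak form of the eikonal equation. Its proof is in Appendix A.
\end{proof}

\subsection{Estimate of the radial Ricci curvature\label{radial}}

For $\psi\in C_{c}^{\infty}((0,1))$ put
\[
L(\psi)=-\int\left(\sn\psi'+(n-1)\cs\psi\right)db=-\int\sn^{2}\left(\sn^{n-1}\psi\right)'d\alpha_{z}.
\]
This quantity depends only on the volumes of the balls centered at $z$.

\begin{proposition}
\label{ricci}If $\psi\geq0$, then
\begin{align}
\int\psi\sn^{2}\Ric_{\kappa}(\nu,\nu)&\geq L(\psi)-C\delta\int\sn^{n+1}|\psi'|\,d\alpha_{z},\label{lower}\\
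\int\psi\sn^{2}\Ric_{\kappa}(\nu,\nu)&\leq L(\psi)+C\Vert\psi\Vert_{C^{1}}\,\delta\left(\delta+\int_{B(z,1)}R_{\kappa}\right).\label{upper}
\end{align}
\end{proposition}

\begin{proof}
Write $\psi(t)=\hat{\psi}(u)$, so that $\hat{\psi}'(u)=\psi'/\sn$. Let $f_{i}$ be either $u_{i}$ or $w_{i}$. Lemma \ref{defect} (i) with $X=\hat{\psi}(u_{i})\nabla f_{i}$ gives
\begin{equation}
\int\hat{\psi}(u_{i})\Ric_{\kappa}(\nabla u,\nabla f_{i})=-\int\hat{\psi}'(u_{i})\,T(\nabla u_{i},\nabla f_{i})-\int\hat{\psi}(u_{i})\langle T,\Hess f_{i}\rangle.\label{test}
\end{equation}

We first treat the middle term. Let $\xi^{\ast}$ be as in Lemma \ref{defect} (iii). The set $\partial u(x)$ lies in the closed ball of radius $\sn(t)$ and meets its boundary. By Proposition \ref{convex} (iii),
\[
(g-\beta)(\xi^{\ast},\xi^{\ast})=|\xi^{\ast}|^{2}=(1+O(\delta))\sn^{2}.
\]
Since $0\leq g-\beta\leq g$, Proposition \ref{convex} (ii) and (iii) now show that, $b$-almost everywhere,
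\begin{align*}
\limsup_{i\to\infty}\left\vert (g-\beta)(\nabla u_{i},\nabla u_{i})-\sn^{2}\right\vert &\leq C\delta\sn^{2},\\
\limsup_{i\to\infty}\left\vert (g-\beta)(\nabla u_{i},\nabla w_{i})-\sn^{2}\right\vert &\leq C\delta\sn.
\end{align*}
The integrands are uniformly bounded, so Fatou's lemma lets us use these estimates under the integral.

For the last term of (\ref{test}) we use $T\geq0$ and (\ref{smooth}):
\begin{align*}
\langle T,\Hess u_{i}\rangle&\leq(n-1)\left(\cs+\tfrac{1}{i}\right)b,\\
\langle T,\Hess w_{i}\rangle&\geq(n-1)\left(\cs-C\delta-\tfrac{1}{i}\right)b.
\end{align*}
Almost everywhere with respect to volume, $\nabla u_{i}\rightarrow\nabla u=\sn(t)\nu$. So the choice $f_{i}=u_{i}$ yields (\ref{lower}). The choice $f_{i}=w_{i}$ yields
\[
\int\psi\Ric_{\kappa}(\nabla u,\nabla w)\leq L(\psi)+C\delta\int(\psi+|\psi'|)\,db.
\]
Since $|\Ric_{\kappa}(\nabla u,\nabla w-\nabla u)|\leq C\delta R_{\kappa}$ and $b(B(z,1))\leq C\delta$, this proves (\ref{upper}).
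\end{proof}

\subsection{The final argument}

\begin{lemma}
\label{small ball}If $|\kappa|(40s)^{2}\leq1$, then $s^{2}\int_{B(p,s)}R_{\kappa}\leq CD(p,20s)$.
\end{lemma}

\begin{proof}
Rescale so that $s=1/4$. Then $|\kappa|\leq10^{-2}$. Put $D=D(p,5)$. For $z\in B(p,1/2)$, Lemma \ref{move} gives $\delta(z,4)\leq CD$.

Apply (\ref{upper}) with a fixed $\psi\geq0$ which equals $1$ on $[1/8,1/4]$. We have $|L(\psi)|\leq CD$ by Lemma \ref{defect} (ii), and $\int_{B(z,1)}R_{\kappa}\leq C$ by (\ref{petrunin}). Writing $\nu_z=\nabla d(z,\cdot)$, we obtain
\begin{equation}
\int_{1/8\leq d(z,y)\leq1/4}\Ric_{\kappa}(\nu_{z},\nu_{z})(y)\,dy\leq CD.\label{one center}
\end{equation}

Now fix $y\in B(p,1/4)$. The points $z$ with $d(z,y)\leq1/4$ lie in $B(p,1/2)$, and
\begin{align*}
\int_{1/8\leq d(z,y)\leq1/4}\Ric_{\kappa}(\nu_{z},\nu_{z})(y)\,dz&=\int_{1/8\leq|v|\leq1/4}\frac{\Ric_{\kappa}(v,v)}{|v|^{2}}\,j_{y}(v)\,d\mu(v)\\
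&\geq\left(c-D(y,1/4)\right)R_{\kappa}(y).
\end{align*}
Here $D(y,1/4)\leq D$ by Lemma \ref{move}. Integrating (\ref{one center}) over $z\in B(p,1/2)$ therefore gives
\[
c\int_{B(p,1/4)}R_{\kappa}\leq CD+D\int_{B(p,1/4)}R_{\kappa}.
\]
By (\ref{petrunin}) the right side is at most $CD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
On $B(p,r)$ put $\sigma(x)=(r-d(p,x))/100$. Choose a maximal family of disjoint balls $B(x_{k},\sigma_{k}/10)$, where $\sigma_{k}=\sigma(x_{k})$. Since $\sigma$ has Lipschitz constant $1/100$, the balls $B(x_{k},\sigma_{k})$ cover $B(p,r)$. On the $k$-th of them, $r-d(p,\cdot)\leq101\sigma_{k}$.

Write $x_{k}=\exp_{p}v_{k}$ with $v_{k}$ minimal. Lemmas \ref{small ball} and \ref{move} give
\[
\int_{B(p,r)}(r-d(p,\cdot))^{2}R_{\kappa}\leq C\sum_{k}D(x_{k},20\sigma_{k})\leq C\sum_{k}\int_{B^{\kappa}(v_{k},20\sigma_{k})}(1-j_{p})\,d\mu.
\]
The model balls in the last sum lie in $\{|v|<r\}$. By (\ref{D alpha}) it remains to bound their overlap.

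By (\ref{hinge}) we have $\bar{d}(v_{k},v_{l})\geq d(x_{k},x_{l})$, so the balls $B^{\kappa}(v_{k},\sigma_{k}/10)$ are disjoint. If $v\in B^{\kappa}(v_{k},20\sigma_{k})$, then $80\sigma_{k}\leq r-|v|\leq120\sigma_{k}$. Hence $B^{\kappa}(v_{k},\sigma_{k}/10)$ has radius at least $(r-|v|)/1200$ and is contained in $B^{\kappa}(v,r-|v|)$. Comparing volumes, this happens for at most $C$ indices $k$.
\end{proof}

\section{The converse and the sharp coefficient\label{further}}

The converse uses the other half of Proposition \ref{ricci}, with a test function that is singular at the center.\medskip

\begin{proof}[Proof of Theorem \ref{converse}]
Rescale so that $r=10$, and let $z\in B(p,1/4)$. Then $\delta(z,4)\leq C\varepsilon$ by Lemma \ref{move}. Let $\zeta\geq0$ be smooth and nonincreasing, equal to $1$ on $[0,1/2]$, and supported in $[0,1)$.

We apply (\ref{lower}) to $\psi=\sn^{-n}\zeta$. To justify this, first multiply $\zeta$ by a cutoff which rises from $0$ to $1$ on $[s,2s]$ with derivative at most $C/s$. This changes the right side of (\ref{lower}) by at most $C\alpha_{z}(2s)$, which tends to $0$ with $s$. For this $\psi$,
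\[
-\sn^{2}(\sn^{n-1}\psi)'=\cs\zeta-\sn\zeta',\qquad\sn^{n+1}|\psi'|\leq n(\cs\zeta-\sn\zeta').
\]
So if $\varepsilon$ is small, (\ref{lower}) and (\ref{D alpha}) give
\[
\int\sn^{2-n}\zeta\Ric_{\kappa}(\nu,\nu)\geq\frac{1}{2}\int\cs\zeta\,d\alpha_{z}\geq cD(z,1/2).
\]
By Lemma \ref{move}, $D(z,1/2)\geq D(p,1/4)$. Thus
\[
D(p,1/4)\leq C\int_{B(z,1)}d(z,y)^{2-n}R_{\kappa}(y)\,dy.
\]
Average this over $z\in B(p,1/4)$, a set of volume at least $c$. Since $\int_{B(y,1)}d(z,y)^{2-n}dz\leq C$, we get $D(p,1/4)\leq C\int_{B(p,2)}R_{\kappa}$.
\end{proof}

For Theorem \ref{sharp} we take $\kappa=0$. Then $\partial_{t}D(z,t)=t^{n-1}\alpha_{z}$, so
\[
E_{z}=t^{2-n}I_{z}-2(t\alpha_{z})',\qquad\text{where }I_{z}(t)=\int_{B(z,t)}R.
\]
We first show that $E_{z}$ is nearly constant.

\begin{lemma}
\label{constant}If $K\geq0$ and $h\in C_{c}^{\infty}((0,1))$, then $\left\vert \int h'E_{z}\,dt\right\vert \leq C(n,h)\,\delta(z,4)^{2}$.
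\end{lemma}

\begin{proof}
Put $\delta=\delta(z,4)$. By Theorem \ref{main}, $I_{z}(1)\leq C\delta$. Every test function is a difference of two nonnegative ones, so Proposition \ref{ricci} gives
\begin{equation}
\int t^{2-n}h\Ric(\nu,\nu)=L(t^{-n}h)+O(\delta^{2})=-\int(th'-h)\,d\alpha_{z}+O(\delta^{2}).\label{step1}
\end{equation}

The Einstein tensor $G=\frac{R}{2}g-\Ric$ is divergence free and has trace $\frac{n-2}{2}R$. Since $K\geq0$, it satisfies $0\leq G\leq\frac{R}{2}g$. Let $\psi\in C_{c}^{\infty}([0,1))$ be constant near $0$. For any smooth $f$,
\[
\int\left(\psi'G(\nu,\nabla f)+\psi\langle G,\Hess f\rangle\right)=0.
\]
Suppose $\psi\geq0$. Taking $f=u_{i}$ and using (\ref{smooth}), we find that
\[
\int\left(t\psi'G(\nu,\nu)+\psi\tr G\right)
\]
is nonnegative. Taking $f=w_{i}$ and using also Proposition \ref{convex} (ii), we find that it is at most $C(n,\psi)\,\delta I_{z}(1)$. By linearity it is $O(\delta^{2})$ for $\psi$ of either sign. In other words,
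\[
\frac{1}{2}\int\left(t\psi'+(n-2)\psi\right)R=\int t\psi'\Ric(\nu,\nu)+O(\delta^{2}).
\]

Choose $\psi$ with $\psi'=t^{1-n}h$. Then $(t\psi'+(n-2)\psi)'=t^{2-n}h'$, so the left side equals $-\frac{1}{2}\int t^{2-n}h'I_{z}\,dt$. The right side is given by (\ref{step1}). Since $\int(th'-h)\,d\alpha_{z}=\int h'\,(t\alpha_{z})'\,dt$, the lemma follows.
\end{proof}

To show that the constant is nearly zero, we pass to a nearby center at which the deficit decays at small scales.\medskip

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $r=1$, and allow constants to depend on $\eta$. For $z\in B(p,1)$ and $0<\lambda\leq1$ put
\[
e(z,\lambda)=\frac{1}{\lambda}\int\eta(t/\lambda)E_{z}(t)\,dt.
\]
By Lemma \ref{move}, $\delta(z,4\lambda)\leq\delta(z,4)\leq C\delta$. Theorem \ref{main} and (\ref{D alpha}) give
\begin{equation}
|e(z,\lambda)|\leq C\delta(z,4\lambda).\label{size}
\end{equation}
So we may assume that $\delta$ is positive and small. The function $\eta(t)-2\eta(2t)$ has integral zero. Hence Lemma \ref{constant}, applied after rescaling, gives
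\begin{equation}
|e(z,\lambda)-e(z,\lambda/2)|\leq C\delta^{2}.\label{dyadic}
\end{equation}

Next put $k(s)=\int_{s}^{\infty}t^{2-n}\eta\,dt$ and $\chi=2t^{2-n}\eta'$. Then
\[
e(z,1)=\int_{\mathcal{M}}k(d(z,y))R(y)\,dy+\int_{\mathbb{R}^{n}}\chi(|v|)\,dv-\int_{\mathcal{M}}\chi(d(z,y))\,dy.
\]
As a function of $z$, the first term has Lipschitz constant at most $CI_{p}(2)\leq C\delta$. The gradient of the last integral is
\[
-\int\chi'(|v|)\frac{v}{|v|}\,j_{z}\,dv=\int\chi'(|v|)\frac{v}{|v|}\,(1-j_{z})\,dv,
\]
which is also $O(\delta)$. Therefore
\begin{equation}
|e(z,1)-e(p,1)|\leq C\delta^{2}\quad\text{for }z\in B(p,\delta).\label{lipschitz}
\end{equation}

Choose $\lambda=2^{-N}$ with $\delta^{2}/2<\lambda\leq\delta^{2}$. By Theorem \ref{converse},
\[
\delta(z,4\lambda)\leq C\lambda^{2-n}I_{z}(160\lambda).
\]
Average this over $B(p,\delta)$, whose volume is at least $c\delta^{n}$. Theorem \ref{main} gives $I_{p}(2\delta)\leq C\delta^{n-1}$, so the average is at most
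\[
C\lambda^{2}\delta^{-n}I_{p}(2\delta)\leq C\delta^{3}.
\]
By (\ref{size}), some $z\in B(p,\delta)$ has $|e(z,\lambda)|\leq C\delta^{3}$. Applying (\ref{dyadic}) $N$ times and then (\ref{lipschitz}), we obtain $|e(p,1)|\leq CN\delta^{2}$. Since $N\leq C\log(2/\delta)$, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere}]
By the Bishop-Gromov theorem, $\delta(p,1)\leq1-\Vol\mathcal{M}/\Vol S^{n}$ for every $p$, and $\mathcal{M}$ is covered by at most $C$ balls of radius $1/2$. Apply Theorem \ref{main} with $\kappa=r=1$ at the center of each.
\end{proof}

For the last corollary we need the following fact. Under its hypotheses, for every $\varepsilon>0$ and $0<s\leq1$,
\begin{equation}
\Vol\{x\in B(p,1):\delta(x,s)>\varepsilon\}\leq C(n,v_0,\varepsilon)\,s^{2}.\label{bad}
\end{equation}
This is the volume estimate of Cheeger, Jiang and Naber for the quantitative $(n-2)$-stratum \cite[Theorem 1.7]{CJN-21}, applied after rescaling to make the curvature bound small. Indeed, a noncollapsed ball which almost splits off $\mathbb{R}^{n-1}$ has almost maximal volume \cite{CC-97}.\medskip

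\begin{proof}[Proof of Corollary \ref{mm}]
Take $\kappa=-1$. We may assume $t\leq1/40$. The integrand is at most $C\delta(x,t)+Ct^{2}$. Let $\varepsilon$ be as in Theorem \ref{converse}. By (\ref{bad}), the set where $\delta(x,40t)>\varepsilon$ contributes at most $C(n,v_0)t^{2}$. Elsewhere,
\[
\delta(x,t)\leq Ct^{2-n}\int_{B(x,40t)}R_{\kappa}.
\]
By Fubini's theorem and (\ref{petrunin}), this part contributes at most $Ct^{2}\int_{B(p,2)}R_{\kappa}\leq Ct^{2}$. For each fixed $t$ the estimate passes to noncollapsed limits by volume convergence \cite{CC-97}.
\end{proof}

\section{Appendices}

\subsection{A}

\begin{proof}[Proof of Lemma \ref{defect} (iii)]
Since $u$ is semiconcave, its partial derivatives in local coordinates are bounded functions of bounded variation. Let $\xi^{\ast}(x)$ be the limit of the averages of $\nabla u$ over small coordinate balls centered at $x$. This limit exists $\mathcal{H}^{n-1}$-almost everywhere, and hence $b$-almost everywhere. It belongs to $\partial u(x)$, because the superdifferential is convex and upper semicontinuous.

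For bounded functions of bounded variation, the distributional derivative satisfies
\[
\mathrm{D}(f_{1}f_{2})=f_{1}^{\ast}\,\mathrm{D}f_{2}+f_{2}^{\ast}\,\mathrm{D}f_{1},
\]
where the star denotes the limit of averages \cite[Theorem 3.96 and Example 3.97]{AFP-00}. Apply this to the identity $|\nabla u|^{2}=2u-\kappa u^{2}$, which holds almost everywhere. We obtain
\[
\Hess u(\xi^{\ast},\cdot)=(1-\kappa u)\,du
\]
as measures. Since $\xi^{\ast}=\nabla u$ almost everywhere with respect to volume, this says that $A(\xi^{\ast},\cdot)=0$.
\end{proof}

\subsection{B}

We check that Theorem \ref{main} is optimal in the sense stated after it. Let $0<h,\gamma<1/4$, and consider the metric $dt^{2}+f(t)^{2}g_{S^{n-1}}$ on $\mathbb{R}^{n}$ with origin $p$. Here $f$ is smooth and concave, $f(t)=t$ for $t\leq1-2h$, and $f'(t)=1-\gamma$ for $t\geq1-h$. Then $K\geq0$ and $R\geq-2(n-1)f''/f$. For $q\geq0$ it follows that
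\[
\int_{B(p,1)}(1-t)^{q}R\geq c\,\gamma h^{q},\qquad D(p,1)\leq C\,\gamma h^{2}.
\]
Letting $h\rightarrow0$ rules out every exponent $q<2$. Taking $q=2$ and letting $\gamma\rightarrow0$ rules out any bound of the form $o(D(p,1))$.

\end{document}
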